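\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vw}{\vc{w}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\LL}{\mathcal{L}^*}
\newcommand{\dd}{{\rm d}}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ess}{{\rm ess}}
\newcommand{\res}{{\rm res}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Inviscid incompressible limits of the full Navier-Stokes-Fourier system
past the formation of acoustic shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
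\maketitle

\begin{abstract}
We study the full Navier-Stokes-Fourier system on a flat three-dimensional torus,
with ill prepared data, Mach number $\ep\to0$, and Reynolds and P\'eclet numbers
$\ep^{-a}$, $\ep^{-b}$, $0<a,b<1/30$. Sound does not disperse in this setting and
may steepen into shocks. We prove that weak solutions nevertheless converge to the
Euler-Boussinesq system on the whole life span of its regular solution. On almost
every torus, the acoustic field is described in the energy norm by entropy solutions
of pairs of Burgers equations, and the dissipation converges to the energy lost in
their shocks.
\end{abstract}

\tableofcontents

\section{Introduction}

A slightly compressible fluid started from general data carries sound waves whose
energy is comparable to that of the flow. In the whole space these waves escape. In a
closed container they stay, and they may steepen into shocks long before the
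underlying incompressible flow loses its regularity. The aim of this paper is to carry
the inviscid incompressible limit beyond that moment.

The density $\vr$, the velocity $\vu$ and the absolute temperature $\vt$ are defined on
a flat torus $\TT=\mathbb{R}^3/\mathcal{L}$ and obey the scaled
Navier-Stokes-Fourier system
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\frac1{\ep^2}\Grad p(\vr,\vt)
=\ep^a\Div\St(\vt,\Grad\vu),\label{i2}\\
\partial_t(\vr s)+\Div(\vr s\vu)+\ep^b\Div\frac{\vc q}{\vt}
=\frac1\vt\Big(\ep^{2+a}\,\St:\Grad\vu-\ep^b\,\frac{\vc q\cdot\Grad\vt}{\vt}\Big).
\label{i3}
\end{gather}
Here $s=s(\vr,\vt)$ is the specific entropy, and
\[
\St=\mu(\vt)\Big(\Grad\vu+\Grad^t\vu-\frac23\Div\vu\,\mathbb{I}\Big),\qquad
\vc q=-\kappa(\vt)\Grad\vt .
\]
We choose the units so that the reference density and temperature are $1$, and take
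ill prepared data
\begin{equation}\label{i4}
\vr(0,\cdot)=1+\ep\vr^{(1)}_{0,\ep},\qquad \vt(0,\cdot)=1+\ep\vt^{(1)}_{0,\ep},\qquad
\vu(0,\cdot)=\vu_{0,\ep}.
\end{equation}
The target problem is the Euler-Boussinesq system without buoyancy,
\begin{equation}\label{l1}
\Div\vv=0,\qquad \partial_t\vv+\vv\cdot\Grad\vv+\Grad\Pi=0,\qquad
\partial_tZ+\vv\cdot\Grad Z=0,
\end{equation}
where $Z$ is the entropy deviation.

Feireisl and Novotn\'y \cite{FN13} justified this limit for weak solutions in
$\mathbb{R}^3$ by means of the relative entropy of \cite{FN12}. Their proof removes
the sound by dispersive estimates, and they list such estimates among the conditions
for extending the result to other domains. Later results for ill prepared data, such as
\cite{FKM,FNS,TWZ}, also use dispersion, if necessary by letting the domain expand.

The closest result without dispersion is that of Masmoudi \cite{Mas} for barotropic
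periodic flows. It allows the viscosity to vanish at any rate, but it holds only while
the filtered acoustic field remains regular. As observed there, this field is governed
by Burgers equations. Its time of regularity is thus determined by the acoustic part
of the data, and it can be arbitrarily short even for $\vv\equiv0$. The periodic limit
with a \emph{fixed} viscosity is treated in \cite{Dan,LM}, and the corresponding
averaged system for heat conducting fluids in \cite{JL}. Weakly nonlinear acoustics
with shocks was derived formally by Majda and Rosales \cite{MR}, see also \cite{HMR}.
It has been justified for weak solutions in one space dimension \cite{DM,Sch2}, and for
smooth solutions in several dimensions \cite{JMR,Sch1}. We are not aware of an earlier
proof of either the inviscid incompressible limit or the acoustic approximation for a
multidimensional gas after its sound waves have broken.

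Our first result, Theorem \ref{T1}, gives the limit (\ref{l1}) on every flat torus and
on the whole life span of $\vv$. The acoustic part of the limit data need only be square
integrable. The second result, Theorem \ref{T2}, identifies the acoustic field, shocks
included, on almost every torus. It also gives the limit of the dissipation, which can
be strictly positive. The price is the restriction $a,b<1/30$. This number is certainly
not optimal, but the dissipative terms cannot be dispensed with, see Section \ref{cr}.

The difficulty is that the total energy balance does not say where the energy lost in a
shock goes. If it went into small vortices rather than into heat, it could alter the
mean flow. A comparison with a viscous shock profile by the relative entropy produces a
Gronwall factor that is exponential in the Reynolds number. We therefore compare the
sound with no profile at all. We prove instead that the acoustic part of \emph{any} weak
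solution satisfies, asymptotically, an energy equality of its own. Subtracting it from
the total balance leaves an energy inequality for the slow variables alone, which is
enough for their stability.

The acoustic energy equality is obtained by estimating the energy flux through a high
frequency, in the spirit of \cite{CET}. In three dimensions such a flux is not
controlled by the viscous bounds. Here, however, only collinear triads survive the
averaging in time, so the flux is effectively one-dimensional. For the averaging we use
the filtering method of Schochet \cite{Sch1} and Grenier \cite{Gre}, with errors that are
polynomial in the frequency. A pressure estimate of the type familiar from the existence
theory \cite{FNbook} supplies the missing control of the high frequencies of the density.

Section \ref{v} contains the hypotheses and Section \ref{m} the results. Uniform bounds
are derived in Section \ref{b}. Section \ref{r} reduces the problem to finitely many
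Fourier modes, and Section \ref{a} collects the averaging estimates. Theorem \ref{T1} is
proved in Section \ref{c} and Theorem \ref{T2} in Section \ref{s}.

\section{Preliminaries, weak solutions}\label{v}

The measure on $\TT$ is normalized, $\|\cdot\|_q$ is the norm of $L^q$, and $\hat f(k)$,
$k\in\LL$, are the Fourier coefficients, where $\LL$ is the dual lattice. We put
$\vc n_k=k/|k|$. The Helmholtz projection $\vc H$ preserves constants, and
$\vc H^\perp={\rm Id}-\vc H$. The symbol $\lesssim$ hides constants independent of $\ep$.

\subsection{Constitutive relations}

We use the hypotheses of \cite{FN13}. With $Y=\vr/\vt^{3/2}$ and $a_R>0$,
\begin{equation}\label{h1}
p=\vt^{5/2}P(Y)+\frac{a_R}3\vt^4,\quad
\vr e=\frac32\vt^{5/2}P(Y)+a_R\vt^4,\quad
s=S(Y)+\frac{4a_R}{3}\frac{\vt^3}{\vr},
\end{equation}
where $P\in C^1[0,\infty)\cap C^3(0,\infty)$, $P(0)=0$, $P'>0$ on $[0,\infty)$, and
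\begin{equation}\label{h2}
\begin{gathered}
0<\frac{\frac53P(Y)-P'(Y)Y}{Y}\lesssim1,\qquad
\lim_{Y\to\infty}\frac{P(Y)}{Y^{5/3}}>0,\\
S'(Y)=-\frac32\,\frac{\frac53P(Y)-P'(Y)Y}{Y^2},\qquad \lim_{Y\to\infty}S(Y)=0 .
\end{gathered}
\end{equation}
The transport coefficients belong to $C^1[0,\infty)$ and satisfy
\begin{equation}\label{h3}
|\mu'|\lesssim1,\qquad \mu(\vt)\gtrsim1+\vt,\qquad
1+\vt^3\lesssim\kappa(\vt)\lesssim1+\vt^3 .
\end{equation}
It follows that
\begin{equation}\label{h4}
p+|\vr s|^{6/5}\lesssim1+\vr^{5/3}+\vt^4,\qquad |\partial_\vt p|\lesssim\vr+\vt^3 .
\end{equation}

\subsection{Weak solutions}

By a \emph{weak solution} in $(0,T)\times\TT$ we mean functions $\vr\ge0$, $\vt>0$, $\vu$
with the following properties.
\begin{itemize}
\item $\vr^{5/3}+\vt^4+\vr|\vu|^2\in L^\infty(0,T;L^1)$, and $\vu$, $\vt^{3/2}$, $\log\vt$
belong to $L^2(0,T;W^{1,2})$.
\item Equations (\ref{i1}), (\ref{i2}) hold in the sense of distributions with the data
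(\ref{i4}). So does
\[
\partial_tG(\vr)+\Div(G(\vr)\vu)+(\vr G'(\vr)-G(\vr))\Div\vu=0
\]
for every $G\in C^1[0,\infty)$ with compactly supported derivative.
\item The entropy balance (\ref{i3}) holds, with the data (\ref{i4}), after its
right-hand side is replaced by a measure $\sigma_\ep$ on $[0,T]\times\TT$ that dominates it.
\item The total energy $\int(\frac12\ep^2\vr|\vu|^2+\vr e)$ does not exceed its initial
value for a.a.\ times.
\end{itemize}
This is the class of \cite[Chapters 2, 3]{FNbook}, where global solutions are
constructed. Our results concern all of its members.

Let $\bar p=p(1,1)$, $\bar s=s(1,1)$, and let
\[
H=\vr(e-s)-\partial_\vr\big(\vr(e-s)\big)(1,1)\,(\vr-1)-(e-s)(1,1).
\]
Define the energy and the dissipation by
\[
E_\ep=\int\Big(\frac12\vr|\vu|^2+\frac{H}{\ep^2}\Big),\qquad
D_\ep(\tau)=\int_0^\tau\!\!\int\Big(\ep^a\frac{\St:\Grad\vu}{\vt}
+\ep^{b-2}\frac{\kappa(\vt)|\Grad\vt|^2}{\vt^2}\Big)\dt .
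\]
The balances of mass, energy and entropy give, for a.a.\ $\tau$,
\begin{equation}\label{v1}
E_\ep(\tau)+D_\ep(\tau)\le E_\ep(\tau)+\ep^{-2}\sigma_\ep([0,\tau]\times\TT)\le E_\ep(0).
\end{equation}

\subsection{Fluctuations}

At the reference state, put $c^2=\partial_\vr p|_s>0$, $\beta=\partial_sp|_\vr$ and
$h=\partial_s\vt|_p>0$. We work with
\[
r=\frac{\vr-1}\ep,\quad \Theta=\frac{\vt-1}\ep,\quad z=\frac{\vr(s-\bar s)}\ep,\quad
\xi=cr+\frac\beta cz,\quad \vm=\vr\vu,\quad U=(\xi,\vm,z).
\]
The components of $U$ are affine functions of $\vr$, $\vr\vu$ and $\vr s$. For
$(\vr,\vt)$ in a compact subset of $(0,\infty)^2$, Taylor's formula and Gibbs' relation
give
\begin{equation}\label{v2}
\begin{aligned}
p-\bar p&=\ep c\,\xi+\ep^2Q(\xi,z)+O\big(\ep^3|(\xi,z)|^3\big),\\
\Theta&=\tfrac\beta c\xi+hz+O\big(\ep|(\xi,z)|^2\big),\\
\ep^{-2}H&=\tfrac12\xi^2+\tfrac h2z^2+O\big(\ep|(\xi,z)|^3\big).
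\end{aligned}
\end{equation}
This defines the quadratic form $Q(\xi,z)=A\xi^2+B\xi z+Cz^2$. The number
\[
\mathcal G=1+A=1+\frac{\partial_\vr^2p|_s}{2c^2}
\]
is the fundamental derivative of gas dynamics. Its value tends to $4/3$ as $a_R\to0$. We
write $\|U\|_h^2=\|\xi\|_2^2+\|\vm\|_2^2+h\|z\|_2^2$.

\section{Main results}\label{m}

We assume that $\vr^{(1)}_{0,\ep}$ and $\vt^{(1)}_{0,\ep}$ are bounded in $L^\infty(\TT)$
and that
\begin{equation}\label{m1}
\vr^{(1)}_{0,\ep}\to\vr^{(1)}_0,\qquad \vt^{(1)}_{0,\ep}\to\vt^{(1)}_0,\qquad
\vu_{0,\ep}\to\vu_0\qquad\text{in }L^2(\TT).
\end{equation}
Then $U(0)\to(\xi_0,\vu_0,Z_0)$ in $L^2$, where
\[
c\,\xi_0=\partial_\vr p\,\vr^{(1)}_0+\partial_\vt p\,\vt^{(1)}_0,\qquad
Z_0=\partial_\vr s\,\vr^{(1)}_0+\partial_\vt s\,\vt^{(1)}_0,
\]
and the derivatives are those of $p(\vr,\vt)$, $s(\vr,\vt)$ at $(1,1)$. Regularity is
required of the slow part only:
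\begin{equation}\label{m2}
\vv_0=\vc H[\vu_0],\ Z_0\ \in W^{\lambda,2}(\TT)\quad\text{for some }\lambda>5/2 .
\end{equation}
System (\ref{l1}) with these data has a unique solution in
$C([0,T_{\max});W^{\lambda,2})\cap C^1([0,T_{\max});W^{\lambda-1,2})$, see \cite{Kato}.

\begin{Theorem}\label{T1}
Let $\TT$ be any flat torus. Assume (\ref{h1})--(\ref{h3}), (\ref{m1}), (\ref{m2}), and
\begin{equation}\label{m3}
0<a<\frac1{30},\qquad 0<b<\frac1{30}.
\end{equation}
Let $T<T_{\max}$, and let $(\vr_\ep,\vt_\ep,\vu_\ep)$ be any weak solutions in
$(0,T)\times\TT$. Then, as $\ep\to0$,
\begin{gather*}
\vc H[\sqrt{\vr_\ep}\vu_\ep]\to\vv\quad\text{in }L^\infty(0,T;L^2(\TT)),\\
\frac{\vr_\ep\big(s(\vr_\ep,\vt_\ep)-\bar s\big)}{\ep}\to Z\quad\text{in }
L^\infty(0,T;L^{6/5}(\TT)).
\end{gather*}
Moreover, $\vc H^\perp[\sqrt{\vr_\ep}\vu_\ep]\to0$ and
$(\vt_\ep-1)/\ep\to hZ+\frac\beta c\hat\xi_0(0)$ weakly-(*) in $L^\infty(0,T;L^2(\TT))$.
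\end{Theorem}

To describe the sound, we suppose that
\begin{equation}\label{dio}
\big||k|-|l|\big|\gtrsim(|k|+|l|)^{-7}\qquad\text{for all }k,l\in\LL,\ l\ne\pm k .
\end{equation}
Almost every lattice has this property, see Lemma \ref{La2}. Let $\mathcal P$ be the set
of primitive vectors of $\LL$. Each $k\ne0$ is uniquely of the form $k=nd$ with $n\ge1$
and $d\in\mathcal P$. For $d\in\mathcal P$ we consider real functions $f_d(t,y)$,
$2\pi$-periodic in $y$, that solve the resonant system of Majda and Rosales \cite{MR},
\begin{equation}\label{mr}
\begin{gathered}
\partial_tf_d+|d|\,\partial_y\Big(c_df_d+\frac{\mathcal G}2f_d^2+\mathcal M_df_{-d}\Big)=0,\\
f_d(0,y)={\rm Re}\sum_{n\ge1}\big(\hat\xi_0(nd)+\vc n_d\cdot\hat\vu_0(nd)\big)e^{iny}.
\end{gathered}
\end{equation}
Here
\begin{gather*}
c_d=\vc n_d\cdot\hat\vu_0(0)+\tfrac12\big(B+\tfrac\beta c\big)\hat Z_0(0)+A\hat\xi_0(0),\\
\widehat{\mathcal M_df}(n)=\tfrac12\big(B-\tfrac\beta c\big)\hat Z(t,2nd)\hat f(n).
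\end{gather*}
The system splits into pairs $(f_d,f_{-d})$. Each pair has a unique entropy solution in
$C([0,T];L^2)$, in the sense recalled in Section \ref{s1}. Norms in $y$ refer to the
normalized measure.

\begin{Theorem}\label{T2}
In addition to the hypotheses of Theorem \ref{T1}, assume (\ref{dio}) and $\mathcal G>0$.
Put $f_{d,\ep}(t,x)=f_d(t,d\cdot x-c|d|t/\ep)$. Then
\begin{gather*}
\sqrt{\vr_\ep}\vu_\ep-\vv-\sum_{d\in\mathcal P}f_{d,\ep}\vc n_d\to0
\quad\text{in }L^\infty(0,T;L^2(\TT)),\\
\xi_\ep-\hat\xi_0(0)-\sum_{d\in\mathcal P}f_{d,\ep}\to0
\quad\text{in }L^\infty(0,T;L^{6/5}(\TT)),
\end{gather*}
and, uniformly in $\tau\in[0,T]$,
\begin{equation}\label{m4}
D_\ep(\tau)\to\sum_{d\in\mathcal P}\big(\|f_d(0)\|_2^2-\|f_d(\tau)\|_2^2\big).
\end{equation}
\end{Theorem}

If $Z_0$ is constant, (\ref{mr}) consists of independent Burgers equations, and Oleinik's
inequality gives $|f_d(\tau)|\le\pi/(\mathcal G|d|\tau)$. The limit in (\ref{m4}) is then
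at least
\[
\sum_{d\in\mathcal P}\Big(\|f_d(0)\|_2^2-\frac{\pi^2}{\mathcal G^2|d|^2\tau^2}\Big)_+ .
\]
Thus smooth data and no forcing can produce a dissipation that survives the limit. This
can happen at any prescribed time before $T_{\max}$, and it leaves no trace on $\vv$.

From now on we omit the index $\ep$ on the solution. The symbol $o(1)$ denotes a quantity
that tends to zero with $\ep$, uniformly in $\tau\in[0,T]$.

\section{Uniform bounds}\label{b}

We fix
\[
K=\ep^{-1/15},\qquad N=\ep^{-1/10},\qquad R=\ep^{-\max\{a,b\}},\qquad
\varpi=RN^{-2}=R\ep^{1/5}.
\]
The acoustic energy will be measured below the frequency $2K$, and its interactions
will be resolved up to the frequency $N$. Hypothesis (\ref{m3}) means that
\begin{equation}\label{b0}
RK^{-1/2}=K^{5/2}\varpi=R\ep^{1/30}\to0 .
\end{equation}
We also fix a smooth function $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on
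$[2,\infty)$.

\subsection{Bounds from the dissipation balance}

The \emph{essential set} is $\{1/2<\vr<2,\ 1/2<\vt<2\}$, and the \emph{residual set} is
its complement. We write $f=[f]_\ess+[f]_\res$ accordingly. The function $H$ dominates
$|\vr-1|^2+|\vt-1|^2$ on the first set and $1+\vr^{5/3}+\vt^4$ on the second, see
\cite[Section 4]{FN13}. Hence (\ref{v1}) yields $\sigma_\ep([0,T]\times\TT)\lesssim\ep^2$
and, for a.a.\ $t$,
\begin{equation}\label{b1}
\begin{gathered}
\|\sqrt\vr\vu\|_2+\|[U]_\ess\|_2+\|\Theta\|_2+\|r\|_{5/3}\lesssim1,\\
\int_\res(1+\vr^{5/3}+\vt^4)\lesssim\ep^2,\qquad \|[U]_\res\|_1\lesssim\ep .
\end{gathered}
\end{equation}
Put
\[
\Lambda(t)=1+\|\vu\|_{W^{1,2}}+\|\Theta\|_{W^{1,2}}
+\ep^{-1}\|\vt^{3/2}-1\|_{W^{1,2}}+\ep^{-1}\|\log\vt\|_{W^{1,2}} .
\]
By (\ref{h3}), (\ref{v1}), (\ref{b1}) and the inequalities of Korn and Poincar\'e,
\begin{equation}\label{b2}
\int_0^T\Lambda^2\dt\lesssim R .
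\end{equation}

\subsection{High frequencies and the residual set}

The bounds (\ref{b1}) allow an energy of order one to sit on the residual set or in fast
oscillations of the density. We show that this does not happen on average in time. Let
$f^{>}$ be the part of $f$ with frequencies $|k|>N/2$.

\begin{Lemma}\label{Lb}
We have
\begin{multline*}
\int_0^T\Big(\|[U]_\ess^{>}\|_2^2+\ep\|[U]_\ess\|_3^3\Big)\dt\\
+\int_0^T\!\!\int_\res\Big(\vr|\vu|^2+|z\vu|+\frac{1+\vr^{5/3}+\vt^4}{\ep^2}\Big)\dt
\lesssim\varpi .
\end{multline*}
\end{Lemma}

\begin{proof}
\emph{Step 1: velocity and temperature.} By (\ref{h4}), (\ref{b1}) and the embedding
$W^{1,2}\subset L^6$,
\begin{equation}\label{b3}
\begin{gathered}
\int_\res\big(\Theta^2+(1+\vr)|\vu|^2+|z\vu|\big)\lesssim\ep^{2/3}\Lambda^2,\\
\ep^{-2}\|\vt^41_{\vt\ge2}\|_{12/7}\lesssim
\ep^{-2}\|\vt^{3/2}-1\|_6^2\,\|[\vt]_\res\|_4\lesssim\ep^{1/2}\Lambda^2 .
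\end{gathered}
\end{equation}
In particular, $\ep^{-2}|\{|\vt-1|\ge1/2\}|\lesssim\ep^{2/3}\Lambda^2$.

\emph{Step 2: a pressure estimate.} Let $g(\vr)=p(\vr,1)-\bar p$. Choose a nondecreasing
$G\in C^1[0,\infty)$ such that $G\le g$, $G=g$ on $[0,2]$, and $G$ is equal to a constant
smaller than $g(3)$ on $[3,\infty)$. Then
\[
(g-G)G\gtrsim\vr^{5/3}1_{\vr\ge3},\qquad \|g-G\|_1\lesssim\ep^2,\qquad
\|G\|_q\lesssim\ep^{2/q}\quad(2\le q\le\infty).
\]
Put $\tilde r=G(\vr)/\ep$. Let $J$ be the Fourier multiplier $1-\chi(4|k|/N)$, which is
bounded on every $L^q$ uniformly in $N$. We test (\ref{i2}) with
$\varphi=\Grad\Delta^{-1}JG(\vr)$. This is justified by mollifying $G(\vr)$ in $x$, as
the estimates below are uniform in the mollification. We get
\begin{multline}\label{b4}
\frac1{\ep^2}\int_0^T\!\!\int(p-\bar p)JG\dt=\Big[\int\vm\cdot\varphi\Big]_0^T\\
+\int_0^T\!\!\int\big(\ep^a\St:\Grad\varphi-\vr\vu\otimes\vu:\Grad\varphi
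-\vm\cdot\partial_t\varphi\big)\dt,
\end{multline}
where $\partial_t\varphi=-\Grad\Delta^{-1}J\big(\Div(G\vu)+(\vr G'-G)\Div\vu\big)$.

The boundary term is at most $\|\vm\|_{5/4}\|\varphi\|_5\lesssim\ep$. The viscous
integrand is bounded by $\|\St\|_{4/3}\|G\|_4\lesssim\ep^{1/2}\Lambda$. In the remaining
terms we write $\vr=1+\ep r$. The convective term and the term containing $\Div(G\vu)$ are
bounded by
\[
\|\vu\|_6^2\big(\|G\|_{3/2}+\ep\|r\|_{5/3}\|G\|_{15}\big)\lesssim\ep\Lambda^2 .
\]
Since $\vr G'-G$ is bounded, the last term is bounded by
\[
\big(N^{-2}\|\Grad\vu\|_2+\ep\|r\|_{3/2}\|\vu\|_6\big)\|\Div\vu\|_2\lesssim N^{-2}\Lambda^2 .
\]
So the right-hand side of (\ref{b4}) is $O(\varpi)$.

On the left-hand side, (\ref{h4}) and the smoothness of $p$ near $(1,1)$ give
\begin{gather*}
p-\bar p=g(\vr)+\ep\,\partial_\vt p(1,1)\,\Theta+p_*,\\
|p_*|\lesssim\ep^2|r\Theta|+\ep^2\Theta^2+\vt^41_{\vt\ge2}.
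\end{gather*}
By (\ref{b3}),
\[
\ep^{-2}\int|p_*JG|\lesssim\|r\|_{5/3}\|\Theta\|_6\|G\|_{30/7}+\|\Theta\|_6^2\|G\|_{3/2}
+\ep^{1/2}\Lambda^2\lesssim\ep^{7/15}\Lambda^2 .
\]
Next, $|\int\Theta J\tilde r|\lesssim N^{-1}\Lambda(\int\tilde rJ\tilde r)^{1/2}$. Finally,
\[
\ep^{-2}\int gJG=\int\tilde rJ\tilde r+\ep^{-2}\int(g-G)G-\ep^{-2}\int(g-G)(1-J)G,
\]
and the last term is $O(\ep N^{3/2})$ by Bernstein's inequality. Since
$\int\tilde rJ\tilde r\ge\|\tilde r^{>}\|_2^2$, Young's inequality gives
\begin{equation}\label{b5}
\int_0^T\Big(\|\tilde r^{>}\|_2^2+\ep^{-2}\int_{\vr\ge3}\vr^{5/3}\Big)\dt\lesssim\varpi .
\end{equation}

\emph{Step 3: conclusion.} We have $\ep|\tilde r|\lesssim1$ and
$|\tilde r-\tilde r^{>}|\lesssim N^{3/2}$. Therefore
\[
\ep\|\tilde r\|_3^3\lesssim\ep N^{3/2}+\|\tilde r^{>}\|_2^2 .
\]
The left-hand side dominates $\ep^{-2}|\{\vr\notin(1/2,2)\}|$. Together with (\ref{b3}) and
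(\ref{b5}), this bounds the residual integral in the lemma. Interpolation gives
$\|[\vu]_\ess\|_3^3+\|\Theta\|_3^3\lesssim\Lambda^{3/2}$, and the bound for
$\ep\|[U]_\ess\|_3^3$ follows.

Let $\tilde U$ be the linearization of $U$ in terms of $(\tilde r,\vu,\Theta)$. On the
essential set,
\[
|U-\tilde U|^2\lesssim\ep(|\tilde r|^3+|\vu|^3+|\Theta|^3).
\]
On the residual set, $|\tilde U|^2\lesssim\ep^{-2}+|\vu|^2+\Theta^2$. Thus
$\int_0^T\|[U]_\ess-\tilde U\|_2^2\dt\lesssim\varpi$. Finally,
$\int_0^T\|\tilde U^{>}\|_2^2\dt\lesssim\varpi$ by (\ref{b2}) and (\ref{b5}).
\end{proof}

\section{Low frequencies and the relative entropy}\label{r}

Let $U^\flat=(\xi^\flat,\vm^\flat,z^\flat)$ be the part of $U$ with frequencies
$|k|\le N$. By (\ref{b1}),
\begin{equation}\label{r0}
\|U^\flat\|_2\lesssim1+\ep N^{3/2}\lesssim1,\qquad \|U^\flat\|_\infty\lesssim N^{3/2}.
\end{equation}
We put $\Theta^\flat=\frac\beta c\xi^\flat+hz^\flat$, $\nu_0=\ep^a\mu(1)$ and
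$\kappa_0=\ep^b\kappa(1)$.

\subsection{Equations for the Fourier coefficients}

With $\mathcal K(\vt)=\int_1^\vt\kappa(y)y^{-1}\dd y$, the field equations take the form
\begin{equation}\label{r1}
\begin{aligned}
\partial_tz+\Div(z\vu)&=\ep^{b-1}\Delta\mathcal K(\vt)+\sigma_\ep/\ep,\\
\partial_t\xi+\frac c\ep\Div\vm&=\frac\beta c\,\partial_tz,\\
\partial_t\vm+\frac c\ep\Grad\xi&=\Div\Big(\ep^a\St-\vr\vu\otimes\vu
-\frac{p-\bar p-\ep c\xi}{\ep^2}\,\mathbb I\Big).
\end{aligned}
\end{equation}
Each $\hat U(k)$ is thus a function of bounded variation in time. We take it right
continuous, with the initial datum as its value at $0-$. Bounds that hold for a.a.\ times
then extend to all times.

Apart from the two terms with the factor $c/\ep$, all fluxes in (\ref{r1}) are bounded in
$L^1((0,T)\times\TT)$. This follows from (\ref{b1}), Lemma \ref{Lb} and, for the dissipative
fluxes, from the Cauchy-Schwarz inequality and the bound on $D_\ep$. We also have
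\begin{multline}\label{r2}
\|\St(\vt,\Grad\vu)-\St(1,\Grad\vu)\|_1+\|\vu-\vm\|_1\\
+\Big\|\frac{\mathcal K(\vt)}\ep-\kappa(1)\Big(\frac\beta c\xi+hz\Big)\Big\|_1
\lesssim\ep\Lambda .
\end{multline}
For the last norm, use (\ref{v2}) on the essential set. On the residual set, use
$|\mathcal K|\lesssim1+\vt^3+|\log\vt|$ and $\|\log\vt\|_6\lesssim\ep\Lambda$.

\begin{Lemma}\label{Lr}
For $|k|\le2K$,
\begin{align*}
\dd\hat\xi+\Big[\frac c\ep ik\cdot\hat\vm
+\frac\beta c\big(ik\cdot\widehat{z^\flat\vm^\flat}+\kappa_0|k|^2\hat\Theta^\flat\big)\Big]\dt
&=\mathsf e^\xi_k,\\
\dd\hat\vm+\Big[\frac c\ep ik\hat\xi+i\,\widehat{\vm^\flat\otimes\vm^\flat}\,k
+ik\,\widehat{Q(\xi^\flat,z^\flat)}
+\nu_0\big(|k|^2\hat\vm+\tfrac13k\,(k\cdot\hat\vm)\big)\Big]\dt&=\mathsf e^{\vm}_k,\\
\dd\hat z+\big[ik\cdot\widehat{z^\flat\vm^\flat}+\kappa_0|k|^2\hat\Theta^\flat\big]\dt
&=\mathsf e^z_k .
\end{align*}
The errors satisfy $|\mathsf e_k|\le(1+|k|)\,\mathsf e$, where $\mathsf e$ is a measure on
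$[0,T]$, independent of $k$, with total mass $O(\varpi)$.
\end{Lemma}

\begin{proof}
By (\ref{v2}) and Lemma \ref{Lb}, the three fluxes $z\vu$, $\vr\vu\otimes\vu$ and
$\ep^{-2}(p-\bar p-\ep c\xi)$ differ by $O(\varpi)$ in $L^1((0,T)\times\TT)$ from $z\vm$,
$\vm\otimes\vm$ and $Q(\xi,z)$ evaluated at $[U]_\ess$.

Let $|k|\le2K\le N/2$. If one of the frequencies $l$, $k-l$ exceeds $N$ in modulus, then
both exceed $N/2$. Truncating $[U]_\ess$ to frequencies at most $N$ therefore changes the
$k$-th coefficient of a quadratic expression by $O(\|[U]_\ess^{>}\|_2^2)$. The truncated
function differs from $U^\flat$ by $O(\ep N^{3/2})$ in $L^2$.

By (\ref{r2}), the error in the dissipative terms is $O((1+|k|)\ep K\Lambda)$. The measure
$\sigma_\ep/\ep$ has mass $O(\ep)$.
\end{proof}

\subsection{Relative entropy}

The density of $E_\ep$ is a convex function $\mathsf E$ of $(\vr,\vm,\vr s)$, hence of $U$.
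Put
\[
\mathcal E_\ep=\int\Big(\mathsf E(U)-\mathsf E(U^\flat)
-\mathsf E'(U^\flat)\cdot(U-U^\flat)\Big)\ge0 .
\]
This is the relative entropy of \cite{FN12,FN13} between the solution and its own low
frequency part, see \cite[Section 3]{FN21}. The reference state is uniformly close to
equilibrium, since $\ep\|U^\flat\|_\infty\to0$.

By (\ref{v2}),
\[
\mathsf E'(U^\flat)=(\xi^\flat,\vm^\flat,hz^\flat)+O(\ep|U^\flat|^2).
\]
The leading term is orthogonal to $U-U^\flat$, and $\|U-U^\flat\|_1\lesssim1$. Therefore
\begin{equation}\label{r3}
E_\ep=\tfrac12\|U^\flat\|_h^2+\mathcal E_\ep+O(\ep N^3).
\end{equation}
The coercivity of the relative entropy \cite[Section 4]{FN13}, together with (\ref{h4}),
(\ref{b1}) and (\ref{r0}), gives
\begin{equation}\label{r4}
\|\sqrt\vr\vu-\vm^\flat\|_2+\|\xi-\xi^\flat\|_{6/5}+\|z-z^\flat\|_{6/5}
\lesssim\mathcal E_\ep^{1/2}+o(1).
\end{equation}

\section{Auxiliary estimates}\label{a}

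\subsection{Averaging}

Let $\vw=\vc H[\vm^\flat]$. For $0<|k|\le N$ define the filtered amplitudes
\[
\alpha_k=\tfrac12e^{ic|k|t/\ep}\big(\hat\xi(k)+\vc n_k\cdot\hat\vm(k)\big),
\]
and set $\alpha_k=0$ for all other $k$. Then $U^\flat=U^0+U^++U^-$, where
\[
U^0=(\hat\xi(0),\vw,z^\flat),\qquad
\hat U^+(k)=e^{-ic|k|t/\ep}\alpha_k\,(1,\vc n_k,0),\qquad U^-=\overline{U^+} .
\]
The decomposition is orthogonal:
\begin{equation}\label{a0}
\tfrac12\|U^\flat\|_h^2=\tfrac12\hat\xi(0)^2+\tfrac12\|\vw\|_2^2+\tfrac h2\|z^\flat\|_2^2
+2\sum_k|\alpha_k|^2 .
\end{equation}
Put $f^\flat_d(t,y)=2\,{\rm Re}\sum_{n\ge1}\alpha_{nd}e^{iny}$. Then
$\sum_d\|f^\flat_d\|_2^2=2\sum_k|\alpha_k|^2$, and
\begin{equation}\label{a1}
U^++U^-=\sum_{d\in\mathcal P}f_d^\flat\big(t,d\cdot x-c|d|t/\ep\big)\,(1,\vc n_d,0).
\end{equation}

For a time dependent sequence $X=(X_k)$ put
\[
\nn{X}_j=\sup_t\|X\|_{\ell^j}+N^{-5/2}\,{\rm Var}_{\ell^j}X ,
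\]
where ${\rm Var}$ is the total variation on $[0-,T]$. We call \emph{slow} the sequences
$\alpha_k$, $\overline{\alpha_{-k}}$, the components of $\hat U^0(k)$, and the constant
sequence $\delta_{k0}$. The singular terms of (\ref{r1}) drop out of their equations. The
differential of the $k$-th entry is thus dominated by $(1+|k|)$ times a measure of bounded
mass that does not depend on $k$. Hence
\begin{equation}\label{a2}
\nn{Y}_2\lesssim1,\qquad \nn{Y1_{|k|\le M}}_1\lesssim M^{3/2}\qquad(1\le M\le N)
\end{equation}
for every slow sequence $Y$.

\begin{Lemma}\label{La1}
Let $\gamma(k,l)\in\mathbb C$ and $\Omega(k,l)\in\mathbb R$ be independent of time, with
$|\gamma|\le\Gamma|\Omega|$. If $Y$ and $Y'$ are slow, then
\[
\sup_\tau\Big|\int_0^\tau\sum_{k,l}\gamma(k,l)X_kY_lY'_{k-l}\,e^{ic\Omega(k,l)t/\ep}\dt\Big|
\lesssim\ep\,\Gamma N^{5/2}\,\nn{X}_1=\ep^{3/4}\,\Gamma\,\nn{X}_1 .
\]
\end{Lemma}

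\begin{proof}
Terms with $\Omega=0$ vanish. In the others, integrate the exponential by parts. Then use
the product rule for functions of bounded variation, the inequality
\[
\sum_{k,l}|X_kY_lY'_{k-l}|\le\|X\|_{\ell^1}\|Y\|_{\ell^2}\|Y'\|_{\ell^2},
\]
and (\ref{a2}).
\end{proof}

Quadratic expressions are covered by taking one factor equal to $\delta_{k0}$. For example,
\[
\sum_{0<|k|\le N}|k|^2|\vc n_k\cdot\hat\vm(k)|^2=2\sum_k|k|^2|\alpha_k|^2
-2\,{\rm Re}\sum_k|k|^2\alpha_k\alpha_{-k}e^{-2ic|k|t/\ep},
\]
and the time integral of the last sum is $O(\ep^{3/4}N)$. By (\ref{r2}),
$\|\Grad\vm^\flat\|_2\lesssim(1+\ep N^{5/2})\Lambda$. Consequently
\begin{equation}\label{a3}
\int_0^T\sum_d|d|^2\|\partial_yf^\flat_d\|_2^2\dt=2\int_0^T\sum_k|k|^2|\alpha_k|^2\dt
\lesssim R .
\end{equation}

\subsection{Resonances}

\begin{Lemma}\label{La2}
(i) Let $k$, $l$, $k-l$ be nonzero vectors of $\LL$ of length at most $N$. Let
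$\Omega=|k|-j|l|-j'|k-l|$ with $j,j'=\pm1$, and write $k=nd$ with $n\ge1$,
$d\in\mathcal P$. Then $\Omega=0$ if and only if $l=n'd$ for an integer $n'$,
$j={\rm sgn}\,n'$ and $j'={\rm sgn}(n-n')$. In all other cases $|\Omega|\gtrsim N^{-3}$.

(ii) Condition (\ref{dio}) holds for almost every lattice.
\end{Lemma}

\begin{proof}
(i) By Heron's formula, the product of the four numbers $|k|\pm|l|\pm|k-l|$ has modulus
$4|k\times l|^2$. The vectors $k\times l$ lie in a fixed lattice. Thus
$|\Omega|\gtrsim N^{-3}$ unless $k$ and $l$ are collinear. If $l=n'd$, then
$\Omega=|d|(n-j|n'|-j'|n-n'|)$ is an integer multiple of $|d|$, and it vanishes only for the
stated signs.

(ii) Let $\mathbb G$ be the Gram matrix of a basis of $\LL$. For $n,m\in\mathbb Z^3$ with
$m\ne\pm n$,
\[
|n\otimes n-m\otimes m|\gtrsim|n-m|\,|n+m|\gtrsim|n|+|m| .
\]
In a bounded set of matrices, those with
$|n\cdot\mathbb Gn-m\cdot\mathbb Gm|\le(|n|+|m|)^{-6}$ therefore have measure
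$O((|n|+|m|)^{-7})$. This is summable over $\mathbb Z^6$. Apply the Borel-Cantelli lemma, and
discard the null set on which one of these differences vanishes.
\end{proof}

\subsection{The amplitude equation}

Let $0<|k|\le2K$. By Lemma \ref{Lr},
\[
\dd\alpha_k+e^{ic|k|t/\ep}\Big[\frac{i|k|}2\mathcal N_k
+\frac23\nu_0|k|^2\vc n_k\cdot\hat\vm(k)
+\frac{\beta}{2c}\kappa_0|k|^2\hat\Theta^\flat(k)\Big]\dt=\mathsf e_k ,
\]
where $|\mathsf e_k|\lesssim|k|\,\mathsf e$, and $\mathcal N_k$ is the $k$-th Fourier
coefficient of
\[
\tfrac\beta c\,z^\flat\,\vc n_k\cdot\vm^\flat+(\vc n_k\cdot\vm^\flat)^2+Q(\xi^\flat,z^\flat).
\]
Insert $U^\flat=U^0+U^++U^-$. The product of $\hat U^j(l)$ and $\hat U^{j'}(k-l)$ has the
phase $\Omega=|k|-j|l|-j'|k-l|$. There are three cases.
\begin{itemize}
\item If $(j,j')$ is $(0,0)$, $(0,-1)$ or $(-1,0)$, then $\Omega\ge|k|$.
\item If $j,j'\ne0$, Lemma \ref{La2} applies. For $k=nd$, the terms with $\Omega=0$ are
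precisely those in which both factors come from the term with index $d$ in (\ref{a1}).
\item The pairs $(1,0)$ and $(0,1)$ have to be kept.
\end{itemize}
In the linear terms, the phases are $0$, $|k|$ and $2|k|$. With
$\eta=\frac23\nu_0+\frac{\beta^2}{2c^2}\kappa_0$ and $k=nd$, we arrive at
\begin{multline}\label{a4}
\dd\alpha_k+\Big[\eta|k|^2\alpha_k+\frac{i|k|\mathcal G}2\widehat{(f^\flat_d)^2}(n)\\
+i\sum_lL_{kl}\,\alpha_l\,e^{ic(|k|-|l|)t/\ep}+\mathcal O_k\Big]\dt=\mathsf e_k ,
\end{multline}
where
\begin{equation}\label{a5}
\begin{aligned}
L_{kl}={}&(\vc n_k\cdot\vc n_l)\,\frac{k+l}2\cdot\hat\vw(k-l)\\
&+\frac{|k|}2\Big(B+\frac\beta c\,\vc n_k\cdot\vc n_l\Big)\hat z^\flat(k-l)
+A|k|\,\hat\xi(0)\,\delta_{kl}.
\end{aligned}
\end{equation}
Here we have used $(k-l)\cdot\hat\vw(k-l)=0$. The term $\mathcal O_k$ is a finite sum of
expressions
\begin{equation}\label{a6}
\sum_l\gamma(k,l)Y_lY'_{k-l}\,e^{ic\Omega t/\ep},\qquad Y,Y'\text{ slow},\qquad
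|\gamma|\lesssim|k|N^5|\Omega| .
\end{equation}
The factor $N^3$ would suffice so far. The factor $N^5\ge K^7$ is chosen for the following
reason: \emph{under (\ref{dio}), the terms of the sum in (\ref{a4}) with $l\ne\pm k$ are also
of the form (\ref{a6}).}

\section{Convergence}\label{c}

Put $\chi_k=\chi(|k|/K)$.

\subsection{The acoustic energy equality}

\begin{Proposition}\label{Pc}
Let $\mathcal C=\LL\setminus\{0\}$. If (\ref{dio}) holds, we also allow
$\mathcal C=\{nd:\ n\ge1,\ d\in\mathcal P'\}$ for any set
$\mathcal P'=-\mathcal P'\subset\mathcal P$. Then
\[
2\sum_{k\in\mathcal C}\chi_k|\alpha_k(\tau)|^2
+4\eta\int_0^\tau\sum_{k\in\mathcal C}\chi_k|k|^2|\alpha_k|^2\dt
=2\sum_{k\in\mathcal C}\chi_k|\alpha_k(0-)|^2+o(1).
\]
\end{Proposition}

\begin{proof}
Multiply (\ref{a4}) by $4\chi_k\overline{\alpha_k}$, take the real part, sum over
$\mathcal C$, and integrate in time. At a jump, $\overline{\alpha_k}$ stands for the mean of
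its one-sided limits.

\emph{Errors and oscillating terms.} The measures $\mathsf e_k$ contribute
$O(K^{5/2}\varpi)$, which is $o(1)$ by (\ref{b0}). By Lemma \ref{La1} and (\ref{a2}), the
terms $\mathcal O_k$ contribute
\[
O\big(\ep^{3/4}\cdot KN^5\cdot K^{3/2}\big)=O(\ep^{1/12}).
\]

\emph{Scattering by the slow field.} Let first $\mathcal C=\LL\setminus\{0\}$. Exchanging $k$
and $l$ in the complex conjugate, we find that the terms containing $L_{kl}$ sum to
\[
2i\sum_{k,l}\big(\chi_kL_{kl}-\chi_l\overline{L_{lk}}\big)\,
\overline{\alpha_k}\,\alpha_l\,e^{ic(|k|-|l|)t/\ep}.
\]
By (\ref{a5}),
\begin{equation}\label{c1}
L_{kl}-\overline{L_{lk}}=\frac{|k|-|l|}2\Big(B+\frac\beta c\,\vc n_k\cdot\vc n_l\Big)
\hat z^\flat(k-l).
\end{equation}
Also $|\chi_k-\chi_l|\lesssim\big||k|-|l|\big|$. Hence
$\chi_kL_{kl}-\chi_l\overline{L_{lk}}$ is a linear form in $\hat U^0(k-l)$ whose coefficients
are $O\big(N\big||k|-|l|\big|\big)$. The small divisor cancels, and Lemma \ref{La1} bounds the
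contribution by $O(\ep^{3/4}N^{5/2})=o(1)$.

Under (\ref{dio}), and for general $\mathcal C$, the terms with $l\ne\pm k$ are included in
$\mathcal O_k$. Those with $l=\pm k$ cancel exactly by (\ref{c1}).

\emph{Flux through the frequency $K$.} Let $\chi^d$ be the multiplier $\chi_{nd}$ acting on
functions of $y$, and write $f=f_d^\flat$. Since $\int f\,\partial_y(f^2)\,\dd y=0$, the
resonant triads with direction $d$ contribute
\[
\mathcal G|d|\int\chi^df\;\partial_y(f^2)\,\dd y
=-\mathcal G|d|\int(1-\chi^d)f\;\partial_y(f^2)\,\dd y .
\]
The function $f$ depends on one variable and has zero mean. Therefore
\begin{gather*}
\|f\|_\infty\lesssim\|f\|_2^{1/2}\|\partial_yf\|_2^{1/2},\\
\|(1-\chi^d)f\|_2\le\|f\|_2^{1/2}\big(K^{-1}|d|\,\|\partial_yf\|_2\big)^{1/2}.
\end{gather*}
As $\|f\|_2\lesssim1$ and $|d|\gtrsim1$, the contribution is
$O(K^{-1/2}|d|^2\|\partial_yf\|_2^2)$. Summing over $d$ and integrating in time, we get
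$O(K^{-1/2}R)$ by (\ref{a3}). This is $o(1)$ by (\ref{b0}).
\end{proof}

\subsection{Viscous and heat conducting terms}

Put
\[
D^{\rm ac}_\ep(\tau)=4\eta\int_0^\tau\sum_k\chi_k|k|^2|\alpha_k|^2\dt .
\]
We claim that this loss of acoustic energy is part of the physical dissipation:
\begin{equation}\label{c2}
D_\ep(\tau)\ge D_\ep^{\rm ac}(\tau)-o(1).
\end{equation}
For any smooth $\vc V$ and $V$, completing squares gives
\begin{align*}
\vt^{-1}\St(\vt,\Grad\vu):\Grad\vu&\ge2\,\St(\vt,\Grad\vu):\Grad\vc V
-\vt\,\St(\vt,\Grad\vc V):\Grad\vc V,\\
\ep^{-2}\vt^{-2}\kappa(\vt)|\Grad\vt|^2&\ge2\ep^{-1}\Grad\mathcal K(\vt)\cdot\Grad V
-\kappa(\vt)|\Grad V|^2 .
\end{align*}
Choose $\hat{\vc V}(k)=\chi_k\,(\vc n_k\cdot\hat\vm(k))\,\vc n_k$ and
$\hat V(k)=\frac\beta c\chi_k\hat\xi(k)$ for $k\ne0$. Their derivatives of order $j$ are
$O(K^{j+3/2})$ uniformly. We use (\ref{r2}), together with
\[
\|\vt\mu(\vt)-\mu(1)\|_1+\|\kappa(\vt)-\kappa(1)\|_1\lesssim\ep
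\]
and $2\chi_k-\chi_k^2\ge\chi_k$. Up to an error $O(\ep K^5R)=o(1)$, we find that
$D_\ep(\tau)$ is at least
\[
\int_0^\tau\sum_{k\ne0}\chi_k|k|^2\Big(\frac43\nu_0|\vc n_k\cdot\hat\vm|^2
+\frac{\beta^2}{c^2}\kappa_0|\hat\xi|^2
+\frac{2\beta h}c\kappa_0\,{\rm Re}\,\hat z\overline{\hat\xi}\Big)\dt .
\]
Express this through the slow sequences. The terms with phase $0$ sum to
$D^{\rm ac}_\ep(\tau)$. The others have phases $\pm|k|$ or $\pm2|k|$, and they are $o(1)$ by
Lemma \ref{La1}. This proves (\ref{c2}).

\subsection{An energy inequality for the slow variables}

By (\ref{m1}) and (\ref{v2}),
\begin{gather*}
E_\ep(0)\to\tfrac12\|(\xi_0,\vu_0,Z_0)\|_h^2,\\
2\sum_k\chi_k|\alpha_k(0-)|^2\to\tfrac12\|\xi_0-\hat\xi_0(0)\|_2^2
+\tfrac12\|\vc H^\perp[\vu_0]\|_2^2 .
\end{gather*}
Lemma \ref{Lr} with $k=0$ gives $\hat\xi(\tau,0)=\hat\xi_0(0)+o(1)$. Insert (\ref{r3}) and
(\ref{a0}) in (\ref{v1}), and subtract the identity of Proposition \ref{Pc}. In view of
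(\ref{c2}), for a.a.\ $\tau$,
\begin{equation}\label{c3}
\tfrac12\|\vw(\tau)\|_2^2+\tfrac h2\|z^\flat(\tau)\|_2^2+\mathcal R_\ep(\tau)
\le\tfrac12\|\vv_0\|_2^2+\tfrac h2\|Z_0\|_2^2+o(1),
\end{equation}
where
\[
\mathcal R_\ep=\mathcal E_\ep+2\sum_k(1-\chi_k)|\alpha_k|^2+|D_\ep-D_\ep^{\rm ac}|\ \ge0 .
\]
The initial acoustic energy no longer appears.

\subsection{Convective terms}

Let $\vv_K$ and $Z_K$ be obtained from $\vv$ and $Z$ by the multiplier $\chi_k$. Since
$\lambda>5/2$, we have $\nn{\hat\vv_K}_1+\nn{\hat Z_K}_1\lesssim1$. Moreover,
$(\vv_K,Z_K)\to(\vv,Z)$ in $C^1([0,T]\times\TT)$. Test the second and third equations of
Lemma \ref{Lr} with $\vv_K$ and $Z_K$. The gradient terms vanish because $\Div\vv_K=0$. The
dissipative terms are $O(\nu_0+\kappa_0)$, and the errors are $o(1)$. Thus
\begin{align*}
\Big[\int\vw\cdot\vv_K\Big]_{0-}^\tau&=\int_0^\tau\!\!\int\big(\vw\cdot\partial_t\vv_K
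+\vm^\flat\otimes\vm^\flat:\Grad\vv_K\big)\dt+o(1),\\
\Big[\int z^\flat Z_K\Big]_{0-}^\tau&=\int_0^\tau\!\!\int z^\flat\big(\partial_tZ_K
+\vm^\flat\cdot\Grad Z_K\big)\dt+o(1).
\end{align*}
Write $\vm^\flat=\vw+\vc g$, where $\vc g$ is a gradient. The terms linear in $\vc g$ have
phases bounded away from zero. They are $O(\ep^{3/4}K)$ by Lemma \ref{La1}.

For the quadratic term we use the cancellation known from \cite{LM,Mas}. With
$\tilde\xi=\xi^\flat-\hat\xi(0)$,
\[
\int\vc g\otimes\vc g:\Grad\vv_K
=-\int\vv_K\cdot\big(\vc g\,\Div\vc g+\tilde\xi\,\Grad\tilde\xi\big),
\]
because $\vc g\cdot\Grad\vc g$ and $\tilde\xi\Grad\tilde\xi$ are gradients. Consider two modes
with polarizations $(1,j\vc n_l,0)$ and $(1,j'\vc n_{l'},0)$, where $j,j'=\pm1$. Their
symmetrized coefficient in the last bracket is
\[
\tfrac i2\,(j\vc n_l+j'\vc n_{l'})\,(j|l|+j'|l'|).
\]
It is bounded by the modulus of the phase, so Lemma \ref{La1} applies with $\Gamma\lesssim1$.

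We may thus replace $\vm^\flat$ by $\vw$, and then $(\vv_K,Z_K)$ by $(\vv,Z)$. Using
(\ref{l1}) and $\Div\vw=0$, we get
\begin{equation}\label{c4}
\begin{aligned}
\int\vw\cdot\vv\,(\tau)&=\|\vv_0\|_2^2
+\int_0^\tau\!\!\int(\vw-\vv)\otimes(\vw-\vv):\Grad\vv\dt+o(1),\\
\int z^\flat Z\,(\tau)&=\|Z_0\|_2^2
+\int_0^\tau\!\!\int(z^\flat-Z)\,(\vw-\vv)\cdot\Grad Z\dt+o(1).
\end{aligned}
\end{equation}

\subsection{Conclusion}

The norms $\|\vv\|_2$ and $\|Z\|_2$ are constant in time. Hence (\ref{c3}) and (\ref{c4}) show
that
\[
X_\ep=\tfrac12\|\vw-\vv\|_2^2+\tfrac h2\|z^\flat-Z\|_2^2+\mathcal R_\ep
\]
satisfies
\[
X_\ep(\tau)\lesssim\int_0^\tau\big(\|\Grad\vv\|_\infty+\|\Grad Z\|_\infty\big)X_\ep\dt+o(1).
\]
By Gronwall's lemma,
\begin{equation}\label{c5}
X_\ep\to0\quad\text{in }L^\infty(0,T).
\end{equation}
Together with (\ref{r4}), this gives the two strong limits in Theorem \ref{T1}.

For fixed $k$, the variation of $\alpha_k$ is bounded uniformly in $\ep$. Therefore
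$U^\pm\to0$ weakly-(*) in $L^\infty(0,T;L^2)$. By (\ref{v2}) and (\ref{b1}), we also have
$\|\Theta-\frac\beta c\xi-hz\|_1\lesssim\ep$, while $\Theta$ is bounded in $L^2$. The weak
limits follow, and Theorem \ref{T1} is proved.

\section{Acoustic shocks}\label{s}

We now assume (\ref{dio}) and $\mathcal G>0$. Until Section \ref{s4}, a pair of directions
$\pm d$ is fixed, and constants may depend on it.

\subsection{The profile system}\label{s1}

The series $\sum_k|k||\hat Z(t,k)|$ converges uniformly in $t$. Hence $\mathcal M_d$ is a
convolution with a kernel of class $C^1$ in $y$, and $\partial_y\mathcal M_d$ is bounded from
$L^1$ to $L^\infty$ and on $BV$. The coupling in (\ref{mr}) is therefore a Lipschitz source
term. Kruzhkov's theory \cite{Kru} and Gronwall's lemma give the following facts.
\begin{itemize}
\item For bounded data, there is a unique bounded entropy solution. It belongs to
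$C([0,T];L^1)$, and it is Lipschitz in that space with respect to the data in $L^1$.
\item For smooth data, let the term $\eta|d|^2\partial_y^2f_{\pm d}$ be added to the
right-hand side. The solutions are bounded uniformly in $\eta$, and they converge in
$C([0,T];L^1)$ to the entropy solution as $\eta\to0$.
\item For $M>0$, the integral $\int(|f_{\pm d}|-M-C_0t)_+^2\,\dd y$ is nonincreasing. Here
$C_0$ is a bound for the source term, which depends on the data only through their $L^1$ norm.
\end{itemize}
For data in $L^2$, the entropy solution is defined by continuity in $L^1$. The last property
makes $|f_{\pm d}|^2$ equi-integrable. Thus the solution belongs to $C([0,T];L^2)$, and it
depends continuously in that space on the data in $L^2$.

We denote by $F_d$ the primitive of $f_d$ in $y$ that has zero mean at $t=0$ and satisfies
\[
\partial_tF_d+|d|\Big(c_df_d+\frac{\mathcal G}2f_d^2+\mathcal M_df_{-d}\Big)=0 .
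\]

\subsection{An approximate Hamilton-Jacobi equation}

Include the terms with $l\ne\pm k$ of (\ref{a4}) in $\mathcal O_k$. By (\ref{a5}), the two
remaining coefficients are
\[
L_{kk}=|k|\,c_d^\ep,\qquad
L_{k,-k}=\frac{|k|}2\Big(B-\frac\beta c\Big)\hat z^\flat(2k)\qquad(k=nd),
\]
where $c_d^\ep(t)=c_d+o(1)$ by (\ref{c5}). Let $\mathcal M_d^\ep$ be defined as
$\mathcal M_d$, with $z^\flat$ in place of $Z$. By the Cauchy-Schwarz inequality and
(\ref{c5}),
\begin{equation}\label{s2}
\|(\mathcal M_d^\ep-\mathcal M_d)f\|_\infty\lesssim\|z^\flat-Z\|_2\|f\|_2=o(1)\,\|f\|_2 .
\end{equation}

Lemma \ref{La1}, applied with $X$ supported at one point, gives
$|\int_0^t\mathcal O_k\dt|\lesssim\ep^{1/4}|k|$. The corrector
\[
\psi_d=2\,{\rm Re}\sum_{n\ge1}\chi_{nd}\,e^{iny}\int_0^t\mathcal O_{nd}\dt
\]
therefore satisfies
\begin{equation}\label{s3}
K\|\psi_d\|_\infty+\|\partial_y\psi_d\|_\infty\lesssim\ep^{1/4}K^3=\ep^{1/20}.
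\end{equation}
Put $\phi_d=\chi^df_d^\flat+\psi_d$. We claim that $\phi_d$ has a primitive $F_d^\ep$ in $y$,
with zero mean at $t=0-$, such that
\begin{equation}\label{s5}
\dd F^\ep_d+\Big[|d|\Big(c_d^\ep\phi_d+\frac{\mathcal G}2\phi_d^2+\mathcal M_d\phi_{-d}\Big)
-\eta|d|^2\partial_y\phi_d\Big]\dt=\mathsf r_d ,
\end{equation}
where $\mathsf r_d$ is a measure in time with values in $L^\infty$ and total variation $o(1)$.

To see this, multiply (\ref{a4}) by $\chi_{nd}e^{iny}/(in)$, sum over $n$, and take twice the
real part. The mean of $F_d^\ep$ is chosen so that (\ref{s5}) holds for the zero mode with no
error. The errors in the other modes are as follows.
\begin{itemize}
\item The measures $\mathsf e_{nd}$ contribute $O(K\varpi)$.
\item The terms containing $\psi_{\pm d}$ are $o(1)$, by (\ref{s3}) and
$\|\chi^df_d^\flat\|_\infty\lesssim K^{1/2}$.
\item The replacement of $\mathcal M_d^\ep$ by $\mathcal M_d$ costs $o(1)$ by (\ref{s2}).
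\item For $f=f_d^\flat$, the inequality
$\|(1-\chi^d)\tilde f\|_\infty\lesssim K^{-1/2}\|\partial_y\tilde f\|_2$, applied to
$\tilde f=f$ and $\tilde f=f^2$, gives
\[
\|\chi^d(f^2)-(\chi^df)^2\|_\infty\lesssim K^{-1/2}\|\partial_yf\|_2^2 .
\]
The time integral of this quantity is $O(K^{-1/2}R)=o(1)$ by (\ref{a3}).
\end{itemize}

\subsection{Comparison}

Take smooth data with zero mean that approximate $f_{\pm d}(0)$ in $L^2$. Let $g_{\pm d}$ be
the corresponding solution of (\ref{mr}) with the viscosity $\eta|d|^2$. Let $G_{\pm d}$ be
its primitives, normalized in the same way as $F_{\pm d}$. Then $W_d=F_d^\ep-G_d$ satisfies
\begin{multline*}
\dd W_d+\Big[|d|\Big(c_d^\ep+\frac{\mathcal G}2(\phi_d+g_d)\Big)\partial_yW_d
-\eta|d|^2\partial_y^2W_d\Big]\dt\\
=\mathsf r_d-|d|\big[(c_d^\ep-c_d)g_d+\partial_y\mathcal M_dW_{-d}\big]\dt .
\end{multline*}
The operator on the left obeys the maximum principle, whatever the size of its drift. The
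functions $g_{\pm d}$ are bounded uniformly in $\ep$, and $\partial_y\mathcal M_{\pm d}$ are
bounded on $L^\infty$. Duhamel's formula and Gronwall's lemma yield
\[
\sup_t\max_\pm\|W_{\pm d}(t)\|_\infty\le C_1\max_\pm\|W_{\pm d}(0-)\|_\infty+o(1),
\]
where $C_1$ does not depend on the smooth data.

Let first $\ep\to0$, so that $\eta\to0$. Then let the smooth data tend to $f_{\pm d}(0)$. By
Section \ref{s1},
\begin{equation}\label{s6}
F^\ep_{\pm d}\to F_{\pm d}\quad\text{uniformly in }[0,T)\times\mathbb R .
\end{equation}

\subsection{Strong convergence}\label{s4}

By (\ref{c5}) and (\ref{s3}), $\|\phi_d-f^\flat_d\|_2=o(1)$. Thus (\ref{s6}) implies that
$f_d^\flat(t)\to f_d(t)$ weakly in $L^2$, uniformly in $t$.

The mean of $F^\ep_d(\tau)$ equals $-\frac12\mathcal G|d|\int_0^\tau\|\phi_d\|_2^2\dt$, and the
same formula with $f_d$ holds for $F_d$. So (\ref{s6}) also gives
\begin{equation}\label{s7}
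\int_0^\tau\|f^\flat_d\|_2^2\dt\to\int_0^\tau\|f_d\|_2^2\dt .
\end{equation}

For $\mathcal P'=-\mathcal P'$, Proposition \ref{Pc} and (\ref{c5}) show that
\begin{equation}\label{s8}
\sum_{d\in\mathcal P'}\|f_d^\flat(t_2)\|_2^2\le\sum_{d\in\mathcal P'}\|f_d^\flat(t_1)\|_2^2+o(1),
\qquad t_1\le t_2 .
\end{equation}
Take $\mathcal P'=\{d,-d\}$, and let $t_\ep\to t$. If $t>0$, average (\ref{s8}) over $t_1$ in a
short interval to the left of $t$, and use (\ref{s7}) and the continuity of $f_{\pm d}$ in $L^2$.
If $t=0$, take $t_1=0-$. In both cases,
\[
\limsup_{\ep\to0}\sum_\pm\|f^\flat_{\pm d}(t_\ep)\|_2^2\le\sum_\pm\|f_{\pm d}(t)\|_2^2 .
\]
Combined with the weak convergence, this gives $f_d^\flat\to f_d$ in $L^\infty(0,T;L^2)$.

Next take $\mathcal P'=\{|d|>M\}$ and $t_1=0-$ in (\ref{s8}). The tails
$\sum_{|d|>M}\|f_d^\flat(t)\|_2^2$ are then bounded by
$\sum_{|d|>M}\|f_d(0)\|_2^2+o(1)$. By Fatou's lemma, the tails of the limit are small as well.
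Consequently
\[
\sum_{d\in\mathcal P}\|f^\flat_d-f_d\|_2^2\to0\quad\text{in }L^\infty(0,T).
\]
The first two assertions of Theorem \ref{T2} now follow from (\ref{a1}), (\ref{r4}) and
(\ref{c5}). Finally, (\ref{c5}) and Proposition \ref{Pc} give
\[
D_\ep(\tau)=D^{\rm ac}_\ep(\tau)+o(1)
=\sum_{d\in\mathcal P}\big(\|f^\flat_d(0-)\|_2^2-\|f^\flat_d(\tau)\|_2^2\big)+o(1),
\]
which is (\ref{m4}). Theorem \ref{T2} is proved.

\section{Concluding remarks}\label{cr}

\begin{itemize}
\item A weak solution in a rectangular box with completely slipping, insulated walls extends
by reflection to a weak solution on a torus. Theorem \ref{T1} therefore applies to such
containers whenever the reflected $\vv_0$ and $Z_0$ satisfy (\ref{m2}). Curved walls are not
covered, as Lemma \ref{La2} uses the flat geometry.

\item The following example, which is not used above, indicates why the dissipative terms must
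enter the proof. Take the isentropic Euler system with $p=\vr^{5/3}$ on the standard torus.
Allow a positive semidefinite Reynolds stress whose energy is covered by the energy defect, as
is done for dissipative solutions \cite{BFH}. Choose smooth, nontrivial acoustic data that
depend on $x_1$ only, with zero means and $u_2=u_3=0$. Then $\vv\equiv0$. By the decay theorem
of Glimm and Lax \cite{GL}, there is an entropy solution that has lost half of its energy at a
time $t_0$ independent of $\ep$. For $t_0<t<t_0+1$ and small $\delta>0$, we may then switch on
the stress
\[
\delta\begin{pmatrix}1&\sin x_1&0\\ \sin x_1&1&0\\0&0&0\end{pmatrix}.
\]
It leaves $\vr$ and $u_1$ unchanged, but drives a shear flow with
$u_2\to-\delta(t-t_0)\cos x_1$. The limit is not $\vv$.

\item We do not know whether Theorem \ref{T1} holds for all $a,b>0$. Nor do we know whether the
acoustic field has a unique limit on the standard torus. There (\ref{dio}) fails, and the
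coefficients (\ref{a5}) couple infinitely many directions.
\end{itemize}

\end{document}
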